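# Soap films bounded by smooth curves can have infinitely many tetrahedral points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that J. Taylor's description of soap films by finitely many smooth faces does not extend to a smooth boundary. Given any closed nowhere dense subset $Z$ of the circle, we perturb one of three coaxial circles in Euclidean $\mathbb R^3$, as little as we wish in $C^\infty$, so that the tetrahedral points of every solution of Reifenberg's Plateau problem accumulate exactly on the image of $Z$. Conversely, such an accumulation set is always closed and nowhere dense. At the points of $Z$ the film is tangent to a cone of type $\mathbb Y$ whose spine is tangent to the boundary. This is the case left open by G. David. The description that he proposed for it is therefore false, and its $\varepsilon$-regularity form already fails for a straight boundary. The cause is a solution of the linearized problem which is homogeneous of degree $2/3$.

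**Résumé en français.** Nous montrons que la description des films de savon due à J. Taylor ne s'étend pas jusqu'à un bord lisse. Les points tétraédriques d'un film d'aire minimale peuvent s'accumuler sur n'importe quel fermé d'intérieur vide d'une composante du bord.

**Key words.** Soap films, Plateau problem, sliding minimal sets, boundary regularity.

# Part I. The results and the tools

## 1. Introduction

This paper asks whether a soap film is made of finitely many smooth pieces near a smooth boundary curve. Far from the boundary, J. Taylor [Ta] proved that it is. A two-dimensional minimal set in $\mathbb R^3$ is locally a $C^1$ image of a plane, of a cone of type $\mathbb Y$ (three half planes meeting at $120^\circ$ along a line, the spine), or of a cone of type $\mathbb T$ (the cone over the edges of a regular tetrahedron). In particular the *tetrahedral points*, meaning the points off the boundary where the third model occurs, are isolated. We shall see that they can accumulate at the boundary, and determine the sets on which they can do so.

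### 1.1. Films and their boundary cones

Let $\Gamma\subset\mathbb R^3$ be a finite union of disjoint closed curves. A compact set $E\supset\Gamma$ *spans* $\Gamma$ when every closed curve in $\mathbb R^3\setminus E$ has an even linking number with each component of $\Gamma$. A *film* for $\Gamma$ is a spanning set of least $\mathcal H^2$ measure which is reduced, that is, equal to the support of $\mathcal H^2|_E$.

By Alexander duality, films are the solutions of Reifenberg's Plateau problem modulo $2$. They exist [R], [DGM]. They are also sliding minimal sets: no deformation that keeps the points of $\Gamma$ in $\Gamma$ decreases their area [D0].

Lawlor and Morgan [LM] proposed a list of behaviors at the boundary, and De Lellis and Glaudo [DG1], [DG2] recently classified the minimal cones that contain a boundary line $L$. There are four kinds:

- half planes bounded by $L$;
- sets of type $\mathbb V$, made of two such half planes at an angle in $[2\pi/3,\pi]$;
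- the cones of $\mathbb Y(L)$, which are the cones of type $\mathbb Y$ with spine $L$;
- cones of type $\mathbb T$.

David [D2] described sliding almost minimal sets near points with any of these blow-up limits, except for $\mathbb Y(L)$. In this last case he expected three $C^{1+a}$ faces that meet along one curve, with at worst some creases along the boundary, and no other singular point [D2, Section 35]. He noted that his monotonicity formula does not exclude tetrahedral points. The main hypothesis in the existence theorem of [DL] is there to avoid the same case.

### 1.2. What happens near $\mathbb Y(L)$

Let $C_\pm$ be the horizontal circles of radius $1$ at heights $\pm h$, centered on the vertical axis, with $h$ small. They bound a classical film $E_0$, made of a disk and two bands of catenoids (see [BM] and Lemma 2.1). Let $\gamma_0$ be the circle where these three faces meet. We parameterize $\gamma_0$ and nearby curves by the polar angle in $\mathbb S^1$.

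**Theorem 1.1.** *Let $Z\subset\mathbb S^1$ be closed with empty interior. Every $C^\infty$ neighborhood of $\gamma_0$ contains a curve $\gamma$ such that, for every film $E$ for $C_+\cup C_-\cup\gamma$, the set of accumulation points of the tetrahedral points of $E$ is exactly $\gamma(Z)$. At each point of $\gamma(Z)$ the blow-up limits of $E$ lie in $\mathbb Y(L)$, where $L$ is the tangent line to $\gamma$.*

Near a point of $\gamma(Z)$, the film is not even homeomorphic to a finite polyhedron. Since $Z$ can be a Cantor set of almost full length, there is no boundary version of Taylor's theorem at almost every point either. The condition on $Z$ is sharp.

**Proposition 1.2.** *Let $E\subset\mathbb R^3$ be a reduced sliding almost minimal set of dimension $2$ in the sense of [D2], with gauge function $Cr^b$ and a boundary curve $\Gamma$ of class $C^{1+b}$, $b>0$. The accumulation points of its tetrahedral points form a closed subset of $\Gamma$ with empty interior in $\Gamma$.*

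The tetrahedral points are not an effect of the curvature of the boundary.

**Theorem 1.3.** *There is a sliding minimal set $F$ in $\mathbb R^3$, whose boundary is a line $L$, which has a tetrahedral point and whose blow-in limits (the limits of $R^{-1}F$ as $R\to\infty$) all lie in $\mathbb Y(L)$.*

So sliding minimal sets that are arbitrarily close to a cone of $\mathbb Y(L)$ can have tetrahedral points arbitrarily close to the center. We do not classify the sets $F$ of Theorem 1.3. We also do not know whether tetrahedral points can accumulate on a real analytic curve.

Nothing like Theorem 1.1 happens for mass minimizing currents in $\mathbb R^3$ [HS]. In $\mathbb R^4$, crossing points can accumulate at a boundary point [DDHM], and so can handles if the metric is perturbed [DDH]. Those examples come from holomorphic functions. Simon [S2] prescribed closed singular sets for stable hypersurfaces, also by perturbing the metric. Here the metric is Euclidean and the films are not explicit.

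### 1.3. The exponent $2/3$

Write $\mathbb R^3=\mathbb R\times\mathbb C$, with points $(t,w)$, and set
$$\omega=e^{2\pi i/3},\qquad K=\bigcup_{j=0}^2\omega^j[0,\infty),\qquad Y=\mathbb R\times K,\qquad L=\mathbb R\times\{0\}.$$
To first order, and apart from a twist around $L$, a film near $Y$ is given by a harmonic map $U$ from a half plane to $\mathbb C$. The boundary values of $U$ give the position of the spine. If $g(t)$ is the position of the boundary curve, that curve lies in the film when $g-U\in K$.

For $g=0$ this constraint is satisfied by $U=-z^{2/3}$, which describes a boundary that passes from one face to another. Since $2/3<1$, this perturbation grows as we zoom in, and it prevents the film from being tangent to a cone of $\mathbb Y(L)$. A topological argument then forces a tetrahedral point.

Two more things are needed to repeat this on a $C^\infty$ curve. First, a crossing of length $r$ must have amplitude $r^m$ with $m$ large, so we have to linearize around curved surfaces. Second, each crossing moves the whole film, while the next one needs an arc of the curve that lies exactly on the spine and exerts no force. We obtain such arcs by minimizing over the curve as well.

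The linearization near $Y$ without a boundary is due to Simon [S1]. Bounding area from below by Steiner trees in slices is the method of [LM].

## 2. Known facts and a topological lemma

**Lemma 2.1.** *For $h$ small there is a film $E_0$ for $C_+\cup C_-$, made of a horizontal disk and two bands of catenoids that meet at $120^\circ$ along a circle $\gamma_0$, which is the only film for $C_+\cup C_-\cup\gamma_0$.*

*Proof.* Slice a film for $C_+\cup C_-$ by a half plane bounded by the axis. The slice connects both points $(1,\pm h)$ to the axis. Otherwise a Jordan curve in the half plane would avoid the film and link $C_+$ or $C_-$ once. By the coarea formula, the area is at least the integral over the polar angle of the weighted lengths $\int\rho\,d\mathcal H^1$ of the slices, where $\rho$ is the distance to the axis.

Consider the networks of least weighted length. Two disjoint paths cost at least $1$, while the minimum is at most $\frac12+2h$. So a minimizer is a tripod of geodesics with a center near $(1,0)$. The center is not $(1,\pm h)$, where the angle would be close to $90^\circ$. Thus we have a horizontal segment and two catenary arcs at $120^\circ$. The arcs are mirror images of each other, so the center has height $0$.

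Rotate the minimizer whose center is farthest from the axis to get $E_0$. It is contractible, so it spans. No other minimizer contains its center, which gives the uniqueness. ∎

A *wire* is a closed curve $\gamma$ in a fixed small $C^{1,1}$ neighborhood of $\gamma_0$. From now on "spanning $\gamma$" and "film for $\gamma$" refer to $C_+\cup C_-\cup\gamma$, and $\mu(\gamma)$ is the area of these films. We fix a thin closed solid torus $\mathcal T$ around $\gamma_0$. For $O\subset\mathbb S^1$, $\mathcal T(O)$ is the part of $\mathcal T$ with polar angle in $O$. We use the following results.

**(A) Limits** [D1]. Films are uniformly Ahlfors regular. If wires $\gamma_n$ tend to $\gamma$ in $C^1$, then $\mu(\gamma_n)\to\mu(\gamma)$, and films for $\gamma_n$ subconverge, in Hausdorff distance and in measure, to a film for $\gamma$. (Spanning passes to Hausdorff limits.) If we dilate around points of the wires by factors that tend to infinity, the films subconverge to a sliding minimal set whose boundary is a line.

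**(B) Density** [D1]. Set $\theta(x,\rho)=\rho^{-2}\mathcal H^2(E\cap B(x,\rho))$. For $x$ on the wire this is nondecreasing in $\rho$, up to an error that tends to $0$ uniformly with $\rho$. If it is constant for a sliding minimal set and a point $x$ of its boundary line, the set is a cone centered at $x$. The density $\theta(x)=\lim_{\rho\to0}\theta(x,\rho)$ is upper semicontinuous along convergent sequences of films and of points on their wires. Hence, for $A\subset\mathbb S^1$ closed, the condition "$\theta<c$ on $\gamma(A)$ for every film" is $C^1$-open in $\gamma$.

**(C) Interior regularity.** Off the boundary Taylor's theorem holds, and a film that is close to a plane in a ball is a smooth graph with small slope in a smaller ball.

A *$Y$-surface* consists of three minimal surfaces, its faces, that are real analytic up to a common boundary curve, its spine, where they meet at $120^\circ$. Suppose that films are stationary in an open set and converge there to a $Y$-surface. Then on compact subsets they are eventually $Y$-surfaces, and they converge smoothly ([S1], see also [CES], together with [KNS]).

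We say that $M$ is a $Y$-surface *over $O$* when $M\cap\mathcal T(O)$ is a $Y$-surface whose $C^1$ distance to $E_0$ is less than a fixed small constant. Its faces are $M_0,M_1,M_2$, with $M_0$ nearly horizontal.

**(D) Boundary regularity.** The four kinds of cones in Subsection 1.1 have densities $\pi/2$, $\pi$, $3\pi/2$, and more than $3\pi/2$. For the first two we use Theorems 31.1, 32.1, 33.1 and 34.1 of [D2], which are extended to curved boundaries in Section 38 there. They give the following in a small ball centered on the boundary, after reducing its radius.

- If $E$ is close to a half plane, it is a $C^1$ surface with boundary.
- If $E$ is close to a set of type $\mathbb V$, it consists of two $C^1$ faces that meet along a $C^1$ curve $\Sigma$, and of thin pieces of surface that join $\Sigma$ to the wire where the two differ. The curve $\Sigma$ consists of the points of type $\mathbb Y$ off the wire and the points of density $\pi$ on the wire.
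- If this set of type $\mathbb V$ is a plane, then $\Sigma$ is the wire and $E$ is a graph with small Lipschitz constant.

In particular there is no tetrahedral point near a point of the wire where $\theta<3\pi/2$, and none near $C_\pm$.

The set $E_0$ cuts $\mathcal T$ into three sectors; pick a point in each. Any two of these points can be joined in $\mathbb R^3\setminus E_0$ by a path which, however we close it up in $\mathcal T$, links $C_+$ or $C_-$ once. By (A), films avoid these paths. So for every film $E$, the three points lie in three different components $\mathcal R_0,\mathcal R_1,\mathcal R_2$ of $\mathcal T\setminus E$.

**Lemma 2.2.** *Let $M$ be a $Y$-surface over a neighborhood of a closed arc $J$. Let $\gamma^0$ be a wire whose points over the two ends of $J$ lie inside two different faces of $M$. Suppose that $\gamma$ is close enough to $\gamma^0$ in $C^1$, and that a film $E$ for $\gamma$ is close enough to $M$ near $\mathcal T(J)$. If $\theta<3\pi/2$ on $\gamma(J)$, then $E$ has a tetrahedral point in $\mathcal T(J)$.*

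*Proof.* Suppose not. Let $\Sigma\subset\mathcal T(J)$ consist of the points of type $\mathbb Y$ off the wire and the points of density $\pi$ on the wire. By (C) and (D), $\Sigma$ is a compact one-dimensional manifold with four boundary points: two near the spine of $M$, and the two ends of $\gamma(J)$.

The label $\{j: x\in\partial\mathcal R_j\}$ is locally constant for $x\in\Sigma$. This is clear off the wire. Near a point of $\Sigma$ on the wire, the two faces of (D) have two sides, the thin pieces do not disconnect the side on which they lie, and every point of $\Sigma$ touches both sides.

The two boundary points near the spine have the label $\{0,1,2\}$. The ends of $\gamma(J)$ have two different labels with two elements. So the arc of $\Sigma$ that starts from an end of $\gamma(J)$ has nowhere to stop. ∎

# Part II. A wire that changes faces

In this part we fix an integer $m\ge3$ and set $\alpha=\frac1{2m}$.

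## 3. The linear problem

Let $D_\rho=\{z=t+iy: |z|<\rho,\ y>0\}$, and set
$$\mathcal D(U)=\frac12\int|\nabla U|^2,\qquad \|U\|_\rho=\sup_{D_\rho}\,(y/\rho)^\alpha|U|.$$
Let $g:\mathbb R\to\mathbb C$ be of class $C^1$. A map $U\in H^1(D_\rho;\mathbb C)$ is *admissible* for $g$ when its trace satisfies $g-U\in K$ on $(-\rho,\rho)$. It is a *minimizer* when it minimizes $\mathcal D$ among the admissible maps that coincide with it outside of a smaller half disk. An *entire* minimizer is a minimizer in every $D_\rho$.

Minimizers are harmonic, and they are continuous up to $\mathbb R$. Indeed, in a half disk of radius $\rho$ centered on $\mathbb R$, compare $U$ with the harmonic map that has the same values on the half circle and for which $g-U$ follows a geodesic of $K$ on the diameter. This gives $\mathcal D(\rho)\le C\rho\mathcal D'(\rho)+C\rho^2$ for the energy $\mathcal D(\rho)$ of $U$ in the half disk, and Morrey's lemma applies.

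**Lemma 3.1.** *Let $U$ be an entire minimizer for $g=0$ such that $\|U\|_R^2+\mathcal D(U;D_R)\le CR^{5/3}$ for every $R>0$. Then $U=0$.*

*Proof.* Composition with a diffeomorphism of the closed half plane preserves admissibility. The corresponding first variation says that the Hopf differential $U_z\overline{U_{\bar z}}$ extends by reflection to an entire function. Its $L^1$ norm on the disk of radius $R$ is $O(R^{5/3})$, so it vanishes, and $U$ is holomorphic or antiholomorphic.

The cube of a point of $K$ is real. So $U^3$ or its conjugate extends to an entire function, whose mean modulus on the circle of radius $R$ is at most $CR^{5/2}$ for every $R>0$. All its Taylor coefficients vanish. ∎

We now design the wire. Set $\nu(t)=1$ for $t>0$ and $\nu(t)=\omega$ for $t<0$. Let $H(z)=z^{2/3}/(1+z^2)$, with $0\le\arg z\le\pi$, and let $c$ be its residue at $i$. On the real line $H(t)=b_1(|t|)\nu(t)$, with $b_1(t)=t^{2/3}/(1+t^2)$.

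Choose a smooth function $b_2\ge0$ on $[0,\infty)$, flat at $0$ and equal to $t^m$ for large $t$, such that $b=b_1+b_2$ satisfies $b'>|b_1'|$ on $(0,\infty)$. Set
$$g_0(t)=\frac{2c}{t-i}+b_2(|t|)\nu(t),\qquad U_0(z)=-H(z)+\frac c{z-i}+\frac c{\bar z-i}.\tag{3.1}$$
Then $g_0$ is smooth, $U_0$ is harmonic with finite energy, and
$$g_0-U_0=b(|t|)\nu(t),\qquad -\partial_yU_0=iH'(t)\qquad\text{on }\mathbb R.\tag{3.2}$$
Thus $g_0-U_0$ vanishes only at $0$, and $|U_0(iy)-g_0(0)|\sim y^{2/3}$ as $y\to0$.

**Lemma 3.2.** *An entire minimizer $U$ for $g_0$ with finite energy is equal to $U_0$.*

*Proof.* Set $V=U-U_0$, so that $V(t)\in b(|t|)\nu(t)-K$ on $\mathbb R$. Choose $R_n\to\infty$ such that $R_n\int_{|z|=R_n}|\nabla V|^2\to0$. On these half circles the oscillation of $V$ tends to $0$, and its mean is $O(\sqrt{\log R_n})$. Since $b(R_n)$ is much larger, $V(R_n)\in\mathbb R$ and $V(-R_n)\in\omega\mathbb R$. Hence $V\to0$ uniformly on the half circles.

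Replace $V$ in $D_{R_n}$ by its homogeneous extension of degree $1$. The result is admissible because $b(t)/t$ is bounded from below, and the energy of the extension tends to $0$. Therefore $\mathcal D(U)\le\mathcal D(U_0)$.

Set $\lambda=|\mathrm{Im}(\bar\nu V)|$ on $\mathbb R$. We claim that
$$\mathcal D(V)\ge\int_{\mathbb R}b'(|t|)\lambda(t)\,dt.\tag{3.3}$$
For each $t$, either $V(t)\in\nu(t)\mathbb R$, or
$$V(t)=\nu(t)\Big(b(|t|)+\tfrac2{\sqrt3}\lambda(t)e^{\pm i\pi/3}\Big).$$
The four choices of signs, for $t$ and in the exponent, correspond to four disjoint open sectors of opening $\pi/3$, which do not meet $\mathbb R\cup\omega\mathbb R$. Since $b$ is increasing, the part of the curve $V(\mathbb R)$ in each sector is a graph in oblique coordinates. For $n$ large, $V(\partial D_{R_n})$ has winding number $\pm1$ around any given point below one of these graphs. So the image of $V$ contains all these points, whose total area is the right-hand side of (3.3). The claim follows from $|\det\nabla V|\le\frac12|\nabla V|^2$.

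Integrating by parts and using (3.2) and (3.3),
$$0\ge\mathcal D(U)-\mathcal D(U_0)\ge\mathcal D(V)-\int|b_1'|\lambda\ge\int(b'-|b_1'|)\lambda.$$
So $\lambda=0$, then $\mathcal D(V)=0$, and $V=0$. ∎

## 4. From films to the linear problem

A *chart* is a smooth diffeomorphism $\Phi$ from a neighborhood of $0$ in $\mathbb R\times\mathbb C$ into $\mathbb R^3$, which maps $Y$ to a $Y$-surface and whose differential is an isometry along $L$.

Each point of the spine of a $Y$-surface is the center of a chart. Indeed the signed distances $d_j$ to the continued faces, suitably oriented, satisfy $\sum a_jd_j=0$ for smooth functions $a_j$ equal to $1$ on the spine. Define $w$ by $\mathrm{Im}(\bar\omega^jw)=a_jd_j$, and let $t$ be the arclength at the nearest point of the spine.

Let $B_\rho$ denote the ball $B(0,\rho)$. When a film $E$ is read in a chart, we measure its distance to $Y$ by
$$\beta(\rho)=\sup\big\{(|w|/\rho)^\alpha\,\mathrm{dist}(w,K):(t,w)\in E\cap B_\rho\big\}.$$

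Consider films $E_n$ for wires $\gamma_n$, charts $\Phi_n$, and positive numbers $s_n,\varepsilon_n\to0$. We read everything in the coordinates $x\mapsto\Phi_n(s_nx)$ and divide lengths by $s_n$. Let $\kappa_n$ be the $C^3(B_4)$ distance between the metric in these coordinates and the flat metric. We call this a *blow-up sequence* when:

1. $\kappa_n\le C\varepsilon_n^{2\alpha}$;
2. the wire is the graph $\{(t,\varepsilon_ng_n(t))\}$, and $g_n\to g$ in $C^1$;
3. $\beta_n(4)\le C_0\varepsilon_n$;
4. the points $(0,-\omega^j)$ lie in three different components of $B_4\setminus E_n$.

Condition 4 comes from the regions $\mathcal R_j$. It passes from one scale to a smaller one as long as $E_n$ stays close to $Y$ in between, which will always be the case.

**Proposition 4.1.** *For a subsequence of any blow-up sequence, there are a minimizer $U$ for $g$ in $D_{1/2}$ and a real harmonic function $W$ that vanishes on $\mathbb R$, with the following properties.*

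(a) *Away from $L$, $E_n$ consists of three graphs $\{(t,\omega^j(y+i\varepsilon_nu_{n,j}(t,y)))\}$, and $u_{n,j}\to W+\mathrm{Im}(\bar\omega^jU)$ locally uniformly in $D_{1/2}$.*

(b) *$\mathcal D(U;D_{1/2})\le C$, where $C$ depends only on $m$, $C_0$ and $\|g\|_{C^1}$.*

(c) *$|w|^\alpha\mathrm{dist}(w,K)\le(C|w|^{\alpha/2}+o(1))\,\varepsilon_n$ on $E_n\cap B_{1/2}$.*

(d) *Suppose that for each $\xi\in C_c^\infty((-\frac12,\frac12);\mathbb C)$ and $n$ large, replacing $g_n$ by $g_n+\xi$ decreases $\mu$ by at most $A(s_n\varepsilon_n)^2$. Then $|\int\nabla U\cdot\nabla X|\le2\sqrt A\,\|\nabla X\|_2$ for all smooth $X$ that vanish near $\{|z|=\frac12\}$.*

By (a) and (c), the limit of $\beta_n(\rho)/\varepsilon_n$ can be computed from $W$ and $U$.

*Proof.* We mostly drop the index $n$.

**Step 1. Graphs and slices.** Set $\delta=N\varepsilon^{1/(1+\alpha)}$, with $N$ a large constant. Then
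$$\varepsilon=o(\delta),\qquad \kappa\delta^2=o(\varepsilon^2),\qquad \delta^3=o(\varepsilon^2).\tag{4.1}$$
Let $\Delta_\rho$ be the triangle $\{w:\mathrm{Re}(\bar\omega^jw)<\rho\text{ for all }j\}$, and call $\mathbb R\times\Delta_\delta$ the tube. By (C) and conditions 3 and 4, in $B_3$ and outside of $\mathbb R\times\Delta_{\delta/2}$ the film consists of three graphs as in (a), with
$$|u_j|\le Cy^{-\alpha},\qquad \varepsilon|u_j|\le\delta/100,\qquad \varepsilon|\nabla u_j|\le1/10.$$
Set $\hat u_j(t,y)=u_j(t,y+\delta)$.

Let $E_t\subset\overline{\Delta_\delta}$ be the slice of $E$ at $t$. It meets $\partial\Delta_\delta$ at three points. By condition 4 they lie in a single component $S_t$ of $E_t$. The point $\varepsilon g_n(t)$ also lies in $S_t$, since otherwise a Jordan curve in the slice would avoid $E$ and link the wire once.

Define $\ell(t)$ by $\mathcal H^1(E_t)=3\delta+\varepsilon^2\ell(t)$. When $\ell(t)$ is finite, $S_t$ contains three arcs that join a point $w_0$ to the three boundary points and are otherwise disjoint. The $j$-th arc has length at least $\delta-\mathrm{Re}(\bar\omega^jw_0)$, and these numbers add up to $3\delta$. So $\ell\ge0$, each arc exceeds its lower bound by at most $\varepsilon^2\ell$, and the rest of $E_t$ has length at most $\varepsilon^2\ell$.

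It follows that we can choose $\psi(t)$, with $g_n-\psi\in K$ and $\varepsilon|\psi|\le\delta/10$, such that
$$S_t\text{ lies within }C\varepsilon\sqrt{\delta\ell}\text{ of }\varepsilon\psi+K,\qquad |\hat u_j(t,0)-\mathrm{Im}(\bar\omega^j\psi)|\le C\sqrt{\delta\ell}.\tag{4.2}$$
Indeed, if $\varepsilon^2\ell/\delta$ is small, Pythagoras gives these estimates for $\varepsilon\psi=w_0$. We then move $w_0$ by at most $C\varepsilon\sqrt{\delta\ell}$ to put the wire on the tripod. Otherwise $\psi=g_n$ works.

**Step 2. A competitor.** For $\frac12<\tau<1$, set $\Omega_\tau=(-\tau,\tau)\times\Delta_{\tau+\delta}$ and $Q_\tau=(-\tau,\tau)\times(0,\tau)$. Using the flat metric, define
$$\mathcal E(\tau)=\varepsilon^{-2}\big[\mathcal H^2(E\cap\Omega_\tau)-\mathcal H^2(Y\cap\Omega_\tau)\big].$$
This function is nondecreasing, and
$$\mathcal E(\tau)\ge\frac13\int_{Q_\tau}|\nabla\hat u|^2+\int_{-\tau}^\tau\ell.\tag{4.3}$$
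The same inequality holds for the derivatives at almost every $\tau$; fix such a $\tau$.

Let $\chi:[-\tau,\tau]\to\mathbb C$ be Lipschitz, with $g_n-\chi\in K$, $\varepsilon|\chi|\le\delta/5$ and $\chi(\pm\tau)=\psi(\pm\tau)$. Let $v_j$ be the harmonic function in $Q_\tau$ with the following boundary values: $\mathrm{Im}(\bar\omega^j\chi)$ on the bottom, and $\hat u_j$ on the other three sides, with an affine correction on the two segments $\{\pm\tau\}\times[0,\delta]$ to make them continuous. By (4.2), the square of the $H^1$ norm of the correction is at most $C\ell(\pm\tau)$. The square of its $L^2$ norm is at most $\delta^3/\varepsilon^2=o(1)$. We claim that
$$\mathcal E(\tau)\le(1+o(1))\mathcal D(v)+C\delta\int|\chi'|^2+o(1)\,(1+\mathcal E'(\tau))^{1/2}.\tag{4.4}$$

Let $F\subset\overline{\Omega_\tau}$ consist of the graphs of the $\varepsilon v_j(t,y-\delta)$ outside of the tube, and of the tripods $\varepsilon\chi(t)+K$ inside. It contains the wire and cuts the prism into three simply connected chambers. Each tripod has length $3\delta$, so the area of $F$ in the tube is at most $6\tau\delta+C\varepsilon^2\delta\int|\chi'|^2$.

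Let $G_j$ be the component of $\partial\Omega_\tau\setminus(E\cup F)$ that contains the $j$-th long edge of the prism. Let $S$ be the rest of $\partial\Omega_\tau$. Then $E'=(E\setminus\Omega_\tau)\cup F\cup S$ spans the wire. Indeed a closed curve that avoids $E'$ enters and leaves each chamber through the connected set $G_j$. So it can be pushed out of $\Omega_\tau$ without crossing $E'$, and then it avoids $E$.

To estimate $S$, take a point of $\{\pm\tau\}\times\Delta_\delta$ outside of the neighborhood in (4.2). The half line from this point, parallel to the bisector of its sector, leads to some $G_j$ unless it meets $E_{\pm\tau}\setminus S_{\pm\tau}$. That set has length at most $\varepsilon^2\ell(\pm\tau)$. Adding the thin regions created by the affine corrections, we get
$$\mathcal H^2(S)\le C\varepsilon\delta^{3/2}\mathcal E'(\tau)^{1/2}=o(\varepsilon^2)\,\mathcal E'(\tau)^{1/2}.$$

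It remains to compare the true metric with the flat one. In the tube they differ by a factor $1+O(\kappa\delta)$. The true area of a graph of height $f$ over a face is the area of the face, plus the integral of
$$af+\mathbf b\cdot\nabla f+\big(\sqrt{1+|\nabla f|^2}-1\big)+O(\kappa)(f^2+|\nabla f|^2).$$
Here $a=\mathrm{div}\,\mathbf b$ because the face is minimal, and $|\mathbf b|\le C\kappa y$ because the metric is flat along $L$. So the linear terms for $E$ and $F$ differ by $O(\kappa\delta^2)$. Now (4.4) follows from (4.1) and the minimality of $E$.

With $g_n+\xi$ in place of $g_n$, the set $E'$ spans the modified wire. Under the assumption of (d), (4.4) then holds with an additional term $A$.

**Step 3. The energy bound.** Set $B=1+\mathcal E'(\tau)$. On the three upper sides of $Q_\tau$, the boundary values of $v$ have $L^2$ norm at most $C$ and $H^1$ norm at most $CB^{1/2}$. So they are bounded by $CB^{1/4}$.

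Take $g_n-\chi$ to vanish at $0$ and to be affine on $[-\tau,0]$ and $[0,\tau]$. Then
$$\mathcal D(v)\le C\|v\|_{L^2(\partial Q_\tau)}\|v\|_{H^1(\partial Q_\tau)}\le CB^{3/4}.$$
Thus $\mathcal E\le C(1+\mathcal E')^{3/4}$ almost everywhere. Where $\mathcal E$ is large this gives $(\mathcal E^{-1/3})'\le-1/C$, so $\mathcal E(3/4)\le C$.

Along a subsequence, $\hat u$ converges weakly in $H^1(Q_{3/4})$, and locally uniformly, to a triple of harmonic functions. Write them as $W+\mathrm{Im}(\bar\omega^jU)$; their total energy is $3\mathcal D(W)+\frac32\mathcal D(U)$. Since $\delta\int\ell\to0$, (4.2) shows that $W$ has zero trace and that $U$ is admissible. This gives (a) and (b).

**Step 4. The estimate near $L$.** For $y\ge2\delta$, interior estimates and (4.3) give $|\nabla u_j|\le C/y$, hence $|u_j|\le C\log(2/y)$. The functions $\varepsilon u_j$ are Lipschitz with energy $o(\delta^2)$, so they are also $o(\delta)$ for $\delta\le y\le2\delta$.

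Consider a piece of the tube of length $\delta$. For $t$ outside of a set of measure $o(\delta)$ we have $\varepsilon^2\ell(t)=o(\delta)$. For such $t$, the set $S_t$ has length at least $3\delta$ and lies within $o(\delta)$ of $K$. The total area of $E$ in this piece is at most $3\delta^2+C\varepsilon^2$, so the rest of $E$ there has area $o(\delta^2)$. By Ahlfors regularity, all of $E$ in the tube lies within $o(\delta)$ of $Y$. Since $\delta^{1+\alpha}=C\varepsilon$, (c) follows.

**Step 5. Minimality.** Let $U'$ be admissible for $g+\xi$ and equal to $U$ outside of $D_{1/2}$. Set $k=g+\xi-U'$ on $\mathbb R$. Almost every $\tau\in(\frac12,\frac34)$ has the following properties:

- $\mathcal E_n'(\tau)$ is bounded along a subsequence;
- the trace of $U$ at $\pm\tau$ is its limit along the vertical sides;
- the function equal to $k$ on $[-\tau,\tau]$, and extended by the constants $k(\pm\tau)$, lies in $H^{1/2}_{loc}$.

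Contract this last function slightly in $t$, mollify it, and compose with a Lipschitz retraction of $\mathbb C$ onto $K$. This approximates it in $H^{1/2}$ by Lipschitz maps $\tilde k$ with values in $K$ that are equal to $k(\pm\tau)$ near $\pm\tau$.

Fix $\tilde k$. By (4.2), $\psi_n(\pm\tau)\to U(\pm\tau)$. So we may apply Step 2 to $\chi=g_n+\xi-\tilde k$, after a modification of $\tilde k$ within $K$ near $\pm\tau$ whose Lipschitz norm tends to $0$. The boundary values of $v$ are bounded in $H^1(\partial Q_\tau)$ and converge uniformly, hence in $H^{1/2}$.

We let $n\to\infty$ in (4.4), use lower semicontinuity on the left, and then let $\tilde k\to k$. This yields
$$\tfrac32\mathcal D(U;Q_\tau)\le\tfrac32\mathcal D(U';Q_\tau)+A,$$
where $A$ is absent if $\xi=0$. So $U$ is a minimizer. Taking $U'=U+aX$, $\xi=aX|_{\mathbb R}$ and optimizing over $a\in\mathbb R$ gives (d). ∎

The next lemma says that the exponent $2/3$ cannot be seen at a point of large density.

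**Lemma 4.2.** *In Proposition 4.1, suppose that $\theta\ge3\pi/2$ at points $x_n=(t_n,\varepsilon_ng_n(t_n))$, with $t_n\to t_0\in(-\frac12,\frac12)$. Then $|U(t_0+iy)-g(t_0)|\le Cy^{5/6}$ for $y$ small.*

*Proof.* Recenter the chart at $(t_n,0)$, and translate the $Y$-surface in $\mathbb R^3$ so that its center becomes $x_n$. This subtracts $g(t_0)$ from $g$ and $U$. So we may assume that $x_n=0$. It is then enough to bound $\Lambda_n/\varepsilon_n$, where
$$\Lambda_n=\sup_{0<\rho\le1}\rho^{-5/6}\beta_n(\rho).$$
Each $\Lambda_n$ is finite because $\beta_n(\rho)\le\rho$.

Suppose that $\Lambda_n/\varepsilon_n\to\infty$. Choose $\rho_n$ with $\beta_n(\rho_n)\ge\frac12\Lambda_n\rho_n^{5/6}$. Then $\rho_n\to0$, and $\varepsilon_n'=\beta_n(\rho_n)/\rho_n$ is much larger than $\varepsilon_n$. After a dilation by $1/\rho_n$,
$$\beta_n(1)=\varepsilon_n',\qquad \beta_n(R)\le2\varepsilon_n'R^{5/6}\quad\text{for }0<R\le1/\rho_n.\tag{4.5}$$

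If $\varepsilon_n'\to0$, Proposition 4.1 applies in every ball, with $g=0$. The limit $(W,U)$ is not zero, by (c). But $W$ grows sublinearly, so $W=0$, and $U=0$ by (b) and Lemma 3.1. This is a contradiction.

So we may assume that $\varepsilon_n'$ is bounded from below. Before the dilation, $\theta(x_n,1/4)\to3\pi/2$ by Step 3, while $\theta(x_n)\ge3\pi/2$. By (A) and (B), the dilated films subconverge to a cone. For a cone, $\beta(R)=R\beta(1)$, which contradicts (4.5). ∎

## 5. No point of density $3\pi/2$ on a flat crossing

**Proposition 5.1.** *Let $M$ be a $Y$-surface over an arc, and $\Phi$ a chart of $M$. For a sequence $r\to0$, let $E_r$ be a film for a wire $\gamma^r$. Suppose that in a fixed neighborhood of $\Phi(0)$, $E_r$ tends to $M$ and $\gamma^r$ is the curve $t\mapsto\Phi(t,r^mg_0(t/r))$. Suppose also that*
$$\mu(\gamma')\ge\mu(\gamma^r)-Cr^{2m}\tag{5.1}$$
*for all wires $\gamma'$ that coincide with $\gamma^r$ outside of this neighborhood and lie within a fixed $C^{1,1}$ distance of $\gamma^r$. Then there is no sequence $x_r\in\gamma^r$ with $x_r\to\Phi(0)$ and $\theta(x_r)\ge3\pi/2$.*

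We have no rate for the convergence of $E_r$ to $M$. So we first need a better reference surface, which we get by twisting $M$.

*Proof.* Suppose that such points exist, and let $t_r\to0$ be their parameters.

**Step 1. Twisting.** Let $q$ be a real polynomial of degree less than $m$. Björling's formula gives a $Y$-surface $M_q$ with the same spine as $M$, whose tangent half planes at $\Phi(t,0)$ are those of $M$ turned by the angle $q(t)$.

We only use $M_q$ at scales $s$ such that $|q|+|q'|\le1$ on $[-s,s]$. After a dilation by $1/s$, the Björling data are within $Cs$ of those of a cone, uniformly on compact subsets of $\mathbb C$. So $M_q$ has a chart for which $\kappa\le Cs$ on any given ball. We denote by $\beta_q$ the function $\beta$ for $E_r$ in this chart, before dilation. We take $\varepsilon=s^{m-1}$, so that $\kappa\le C\varepsilon^{2\alpha}$.

Suppose that we replace $q$ by $q(t)+\varepsilon Q'(t/s)$, where $Q$ is a fixed real polynomial of degree at most $m$. The new faces are graphs over the old ones, and their rescaled heights divided by $\varepsilon$ tend to $\mathrm{Im}\,Q(z)$. This is because Björling's formula depends smoothly on the data, and $\mathrm{Im}\,Q$ is the harmonic function with Cauchy data $(0,Q')$. In a blow-up limit, this change subtracts $\mathrm{Im}\,Q$ from $W$ and does not affect $U$.

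Let $\eta>0$ be small, depending on $m$. We want to keep the estimate
$$\beta_q(4s)\le\eta s^m\tag{5.2}$$
down to scales comparable to $r$. Choose $s_0=s_0(r)\to0$ so slowly that (5.2) and condition 4 hold for $q=0$ and $s=s_0$, and that $r+|t_r|=o(s_0)$.

**Step 2. The scales $s\gg r$.** Consider a sequence of pairs $(s,q)$ that satisfy (5.2) and condition 4, with $s\le s_0$, $s/r\to\infty$, and $|q|+|q'|\le\sqrt{s_0}$ on $[-s,s]$. This is a blow-up sequence with $g(t)=|t|^m\nu(t)$. We claim that $U=0$.

The perturbations of the wire in (d) have $C^{1,1}$ norm $O(s^{m-2})$. So by (5.1), (d) holds for every $A>0$. Then $\partial_yU=0$ on $\mathbb R$, and $U$ and $W$ extend harmonically by reflection. By (5.2) they are bounded by $C\eta$ in $D_{1/4}$.

For $\frac18<t<\frac14$, the condition $t^m-U\in K$ forces $U\in\mathbb R$. Similarly $U\in\omega\mathbb R$ on $(-\frac14,-\frac18)$. By analyticity both conditions hold on the whole diameter. So $U$ has zero Cauchy data, and $U=0$.

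Let $\mathrm{Im}\,Q$ be the Taylor polynomial of $W$ of degree $m$, and set
$$\tilde q(t)=q(t)+s^{m-1}Q'(t/s).\tag{5.3}$$
The coefficients of $Q$ are at most $C\eta$. By (a) and (c),
$$\limsup s^{-m}\beta_{\tilde q}(4\sigma s)\le C\eta\sigma^{m+1}<\eta\sigma^m$$
if $\sigma$ is small, depending only on $m$.

By contradiction, we deduce that there is an $R_0$ with the following property. If $r$ is small and $(s,q)$ is as above, except that we only assume $s\ge R_0r$, then (5.2) holds for $\sigma s$ and some $\tilde q$ of the form (5.3), with bounded $Q$.

We iterate this from $(s_0,0)$, and get polynomials $q_k$ at the scales $s_k=\sigma^ks_0$, until $s_k<R_0r$. This is allowed, since $|q_k|+|q_k'|\le Cs_0^{m-2}\le\sqrt{s_0}$ on $[-s_k,s_k]$.

If $|t_r|/r\to\infty$ along a subsequence, blow up at the scale $s_k$ for which $\sigma/5<|t_r|/s_k\le1/5$. We just saw that $U=0$, so Lemma 4.2 gives $g(t_0)=0$ for some $t_0\ne0$. This is false. Hence $t_r/r$ is bounded.

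**Step 3. The scale $r$.** Blow up at the scale $r$, in the chart of the last polynomial $q$. When $s_k/r$ is bounded, $q$ differs from $q_k$ by a bounded number of changes (5.3). So Proposition 4.1 applies in every ball, and gives an entire minimizer $U$ for $g_0$.

The changes (5.3) do not affect $U$, so $\|U\|_R\le C\eta R^m$ for $R$ large. By (d) and (5.1),
$$\Big|\int\nabla U\cdot\nabla X\Big|\le C\|\nabla X\|_2$$
for all smooth $X$ with bounded support. By the Riesz theorem, $U=U_1+P$, where $U_1$ has finite energy and $P$ is harmonic with $\partial_yP=0$ on $\mathbb R$.

The quadratic means of $U_1$ on $D_R$ and on $[-R,R]$ are $O(\sqrt{\log R})$. Hence $P$ is a polynomial, and $|P(t)|\le C\eta|t|^m$ for $|t|$ large. On at least half of $[R,2R]$ we have $|U_1|\le\log R$. At these points $g_0-U\in K$ must be real, so $|\mathrm{Im}\,P|\le\log R+1$. Thus $\mathrm{Im}\,P$ is constant on $\mathbb R$. The same holds for $\mathrm{Im}(\bar\omega P)$, so $P$ is constant.

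Therefore $U$ has finite energy, and $U=U_0$ by Lemma 3.2. By the sentence that follows (3.2), $U_0$ does not satisfy the conclusion of Lemma 4.2 at any $t_0$. This is the desired contradiction. ∎

# Part III. Infinitely many crossings

## 6. Adding crossings while keeping the wire slack

We fix a nonempty closed set $Z\subset\mathbb S^1$ with empty interior.

**Definition 6.1.** Let $\gamma$ be a smooth wire. Let $O\supset Z$ be either $\mathbb S^1$ or a finite union of open arcs that all meet $Z$. The pair $(\gamma,O)$ is *slack* when:

- **(S1)** $\mu(\gamma')\ge\mu(\gamma)$ for all wires $\gamma'$ that are close enough to $\gamma$ in $C^{1,1}$ and equal to $\gamma$ outside of $O$.
- **(S2)** Every film for $\gamma$ is a $Y$-surface over $O$. For one of them, $M$, the set $\gamma(O)$ lies in the closed face $M_0$, and $\gamma$ follows the spine of $M$ over a neighborhood of $Z$.
- **(S3)** For every film, $\theta<3\pi/2$ on $\gamma(\mathbb S^1\setminus O)$.

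By Lemma 2.1, $(\gamma_0,\mathbb S^1)$ is slack.

**Proposition 6.2.** *Let $(\gamma,O)$ be slack, $m\ge3$ and $\epsilon>0$. There are a slack pair $(\tilde\gamma,\tilde O)$ and finitely many closed arcs $J_i\subset\mathbb S^1\setminus Z$ of length less than $\epsilon$, such that:*

- *$\|\tilde\gamma-\gamma\|_{C^{m-1}}<\epsilon$, and $\tilde O$ lies within $\epsilon$ of $Z$;*
- *every point of $Z$ lies within $\epsilon$ of some $J_i$;*
- *for wires close enough to $\tilde\gamma$ in $C^1$, every film has a tetrahedral point in each $\mathcal T(J_i)$.*

*Proof.* **Step 1. The crossings.** By (A), (B) and (S3), the angles at which $\theta\circ\gamma\ge3\pi/2$ for some film form a compact subset of $O$. Choose an open set $O'\Subset O$ that contains it, with one component in each component of $O$.

Since $Z$ has empty interior, we can choose finitely many disjoint closed arcs $A_i\subset O'\setminus Z$ near which $\gamma$ follows the spine of $M$. We put at least one in each component of $O'$, and arrange that every point of $Z$ lies within $\epsilon$ of an end of some $A_i$.

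Then choose open sets
$$Z\subset\tilde O\Subset O_1\Subset O_2\Subset O_3\Subset O'\setminus\bigcup A_i.$$
Here $\tilde O$ is a finite union of arcs that meet $Z$, and each of the other sets is obtained by slightly enlarging these arcs. We require that $O_3$ lie within $\epsilon$ of $Z$, and that $\gamma$ follow the spine over $O_3$. The $J_i$ are short arcs in $O'\setminus O_3$, centered at the ends of the $A_i$.

Fix two smooth functions. The first is $\chi:\mathbb S^1\to[0,1]$, supported in $\tilde O$ and equal to $1$ near $Z$. The second is $\phi:\mathbb S^1\to[0,\pi/2]$, supported in $O_2$ and equal to $\pi/2$ on $O_1$.

Let $\eta>0$ be small, depending on these choices. Choose a wire $\gamma^0\subset M$, equal to $\gamma$ outside of a compact subset of $O$, with $\|\gamma^0-\gamma\|_{C^{m-1}}$ much smaller than $\eta$, and with the following properties.

- Over $\overline{O'}$, it lies in the open face $M_1$ inside the $A_i$, and in the open face $M_0$ outside of them.
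- Near each end of an $A_i$, it is the curve $\Phi(t,|t|^m\nu(t))$ for some chart $\Phi$ of $M$. It is smooth elsewhere.
- Over each component of $O'$, and away from $O_3$, it contains a nowhere analytic arc in $M_0$ and another one in $M_1$.

For $r$ small, define $\gamma^r$ by replacing $|t|^m\nu(t)$ with $r^mg_0(t/r)$ near the ends of the $A_i$, cutting off the first term of $g_0$ at a fixed distance. Then $\gamma^r$ is smooth, and it tends to $\gamma^0$ in $C^{m-1}$. Also
$$\mu(\gamma^r)\le\mu(\gamma)+Cr^{2m}.\tag{6.1}$$
Indeed, without the first term of $g_0$ we get a curve that is homotopic to $\gamma$ in $M$, so $M$ spans it. We can map this curve to $\gamma^r$ by a diffeomorphism $\mathrm{id}+X$ supported in $\mathcal T(O)$, with $|\nabla X|\le Cr^{m-1}(1+d/r)^{-2}$ at distance $d$ from the crossings. Since $M$ is stationary there, its area increases by at most $C\int_M|\nabla X|^2\le Cr^{2m}$.

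**Step 2. Minimizing over the wire.** Consider the wires $\gamma^r+\xi$ such that $\|\xi\|_{C^{1,1}}\le\eta$, $\xi$ vanishes outside of $O_2$, and $\xi$ is vertical outside of $\tilde O$. Denote by $\xi_3$ the vertical component, and set
$$\Pi(\xi)=\inf\big\{\|\zeta\|^2_{H^1(\mathbb S^1\times(0,\infty))}:\ \xi_3\cos\phi=\zeta(\cdot,0)\sin\phi\big\}\in[0,\infty].$$
This penalization is lower semicontinuous, vanishes at $0$, and does not depend on the values of $\xi$ in $O_1$. So $\mu(\gamma^r+\xi)+\Pi(\xi)$ has a minimum.

We call $(\xi,E)$ an *optimal pair* when $\xi$ attains this minimum and $E$ is any film for $\gamma^r+\xi$. By (S1) and (6.1),
$$\mu(\gamma)\le\mu(\gamma^r+\xi)\le\mu(\gamma)+Cr^{2m},\qquad \Pi(\xi)\le Cr^{2m}.\tag{6.2}$$
Steps 3 to 5 apply to all optimal pairs, as $r\to0$.

**Step 3. The films tend to $M$ over $\overline{O'}$.** Let $(\xi^0,F)$ be a limit of optimal pairs. Then $F$ is a film for $\gamma^0+\xi^0$ with area $\mu(\gamma)$. By (S1) it is stationary in $\mathcal T(O)$, even across the wire. Since $\eta$ is small, $F$ is close to a film for $\gamma$. By (S2) and (C), it is a $Y$-surface over a neighborhood of $\overline{O'}$.

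Now $F$ contains the nowhere analytic arcs of $\gamma^0$. Two analytic surfaces that share such an arc coincide near it. By analytic continuation, $F_0\cup M_0$ and $F_1\cup M_1$ are graphs over the continued faces of $E_0$. These two graphs meet at most once for each polar angle, so $F$ and $M$ have the same spine. The third faces then have the same Cauchy data, and $F=M$ over a neighborhood of $\overline{O'}$.

In particular $\xi^0=0$ outside of $\tilde O$, where it is vertical.

**Step 4. Densities.** For $r$ small, $\theta<3\pi/2$ on the wire outside of $\tilde O$. Outside of $O'$ this follows from (B), because $\eta$ is small.

Over $\overline{O'}\setminus\tilde O$, the limiting wire lies in an open face of $M$, except at the ends of the $A_i$. So by (B), a sequence of counterexamples would accumulate at one of these crossings. Proposition 5.1 excludes this, since (5.1) follows from (S1) and (6.2).

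**Step 5. The wire is smooth outside of $\tilde O$ and exerts no force over $O_1$.** Write $M_0$ as the graph of a function $f$ over the horizontal plane. In this plane we use the polar angle $t$ and the signed radial distance $y$ to the projection of $\gamma^0$. Let $Q=\{t\in O_3,\ |y|<d\}$, with $d$ so small that $\overline Q$ lies under the open face $M_0$.

By (C) and (D), above $\overline Q$ the set $E\cap\mathcal T$ is the graph of $f+u$, where $u$ tends to $0$ in Lipschitz norm. Also $u(t,0)=\xi_3(t)$ outside of $\tilde O$.

We first check that $E$ spans the curve $\gamma^u$ obtained by lifting $\gamma^r$ vertically by $u(\cdot,0)$. Let $I$ be a component of $O_1$, and consider the topological ball $\Omega=\mathcal T(\overline I)$. By (C) and (D), $E$ cuts $\partial\Omega$ into three disks, one in each $\mathcal R_j$. So a path in $\Omega\setminus E$ that starts and ends on $\partial\Omega$ does so in the same disk. Hence every closed curve that avoids $E$ is a sum of closed curves that avoid $E$ and lie either inside or outside of $\Omega$.

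The horizontal face of $E$ is a Lipschitz graph on the inner side of $\gamma^u$. Along this graph we can push $\gamma^u\cap\Omega$ to $\partial\Omega$. So a curve inside $\Omega$ does not link $\gamma^u$. A curve outside of all the balls $\Omega$ links $\gamma^u$ as it links $\gamma^r+\xi$. Thus $E$ spans $\gamma^u$.

Let $G$ be a smooth uniformly convex function with bounded Hessian, such that $G(p)\ge\sqrt{1+|p|^2}$, with equality for $|p|\le1$. Let $(u^*,\zeta^*)$ be the unique minimizer of
$$\mathcal J(v,\zeta)=\int_QG(\nabla f+\nabla v)+\|\zeta\|^2_{H^1},$$
under the constraints
$$v=u\ \text{ on }\partial Q,\qquad v\cos\phi=\zeta\sin\phi\ \text{ on }\{y=0\}.$$
If $\zeta$ realizes $\Pi(\xi)$, then $(u,\zeta)$ is a competitor, and $\mathcal J(u,\zeta)\to\mathcal J(0,0)$. Since $f$ solves the minimal surface equation, uniform convexity shows that $(u^*,\zeta^*)\to0$ in $H^1$.

Fold $Q$ along $\{y=0\}$. The triple $(u^*(t,y),u^*(t,-y),\zeta^*(t,y))$, $y>0$, minimizes a smooth uniformly convex functional, under the constraint that its trace lie on the line spanned by $(\sin\phi,\sin\phi,\cos\phi)$. In a smooth moving frame, this is a Dirichlet condition on two components and no condition on the third. This is the reason for our choice of $\Pi$.

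The standard elliptic theory therefore applies near $\overline{O_2}\times\{0\}$. Tangential difference quotients give $H^2$ bounds. Meyers' estimate improves them to $W^{2,p}$ for some $p>2$, so in dimension $2$ the gradient is Hölder continuous. Schauder estimates then bound all the derivatives, independently of $r$. By interpolation, $u^*(\cdot,0)$ tends to $0$ in $C^\infty$.

So the vertical field $\xi^*$ with $\xi^*_3=u^*(\cdot,0)$ is allowed in Step 2, and $\Pi(\xi^*)\le\|\zeta^*\|_{H^1}^2$. On each side of $\{y=0\}$, $u^*$ solves a uniformly elliptic equation with small continuous boundary values, so it is small and continuous on $\overline Q$.

Replace the graph of $f+u$ with the graph of $f+u^*$. The new set is the image of $E$ by a homeomorphism of $\mathbb R^3$ that maps $\gamma^u$ to $\gamma^r+\xi^*$, so it spans this wire. The optimality of $(\xi,E)$ yields $\mathcal J(u,\zeta)\le\mathcal J(u^*,\zeta^*)$, and hence $u=u^*$.

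Thus $\xi=\xi^*$ outside of $\tilde O$, and $(\xi^*,E)$ is an optimal pair too. Over $O_1$ the constraint does not involve $v$, so $f+u$ solves the minimal surface equation across $\{y=0\}$. Hence $E$ is stationary in $\mathcal T(O_1)$. By (C), it is a $Y$-surface over a neighborhood of the closure of $\tilde O$, and it converges smoothly to $M$ there.

**Step 6. Back to the spine.** Pick one optimal pair $(\xi^*,E)$ as above. Let $\tilde\gamma=\gamma^r+\xi^*$ outside of $\tilde O$. Over $\tilde O$, let $\tilde\gamma$ be the curve in the closed horizontal face of $E$ whose projection is the convex combination, with weights $\chi$ and $1-\chi$, of the projections of the spine of $E$ and of $\gamma^r+\xi^*$.

This wire is smooth. As $r\to0$ it tends in $C^{m-1}$ to the curve in $M$ obtained in the same way from $\gamma$ and $\gamma^0$. By our choice of $\gamma^0$, for $r$ small we get $\|\tilde\gamma-\gamma\|_{C^{m-1}}<\epsilon$, and $\tilde\gamma=\gamma^r+\tilde\xi$ with $\|\tilde\xi\|_{C^{1,1}}\le\eta/2$.

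The curve $\tilde\gamma$ is homotopic to $\gamma^r+\xi^*$ in $E$, and $\Pi(\tilde\xi)=\Pi(\xi^*)$. So $(\tilde\xi,E)$ is optimal. Since $\Pi$ ignores changes over $\tilde O$, the pair $(\tilde\gamma,\tilde O)$ satisfies (S1).

Every film for $\tilde\gamma$ forms an optimal pair with $\tilde\xi$. So (S2) follows from Step 5 and the definition of $\tilde\gamma$, and (S3) follows from Step 4.

Finally, Steps 3 and 4 show that Lemma 2.2 applies on each $J_i$ to all the films for $\tilde\gamma$. By (A) and (B), it still applies for nearby wires. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.1.* If $Z$ is empty, take $\gamma=\gamma_0$. Otherwise start from $(\gamma_0,\mathbb S^1)$ and apply Proposition 6.2 repeatedly, with $m_k\to\infty$ and $\epsilon_k\to0$. We get slack pairs $(\gamma_k,O_k)$ and arcs $J_{k,i}$.

Every film for $\gamma_k$ has three properties:

- it has a tetrahedral point in each $\mathcal T(J_{k,i})$;
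- $\theta<3\pi/2$ on the wire outside of $O_k$;
- $\theta<3\pi/2+2^{-k}$ on the whole wire.

These properties persist for wires that are close to $\gamma_k$ in $C^1$. Choose $m_k$ large and $\epsilon_k$ small enough for $\gamma_k$ to converge in $C^\infty$ to a wire $\gamma$ in the given neighborhood, whose films have these properties for every $k$. Let $E$ be one of them.

If $t\notin Z$, then $t\notin O_k$ for some $k$, and by (D) there is no tetrahedral point near $\gamma(t)$. Tetrahedral points do not accumulate on $C_\pm$ or away from the boundary either.

If $t\in Z$, there are tetrahedral points whose polar angles differ from $t$ and tend to $t$. They can only accumulate at $\gamma(t)$. By (D) this forces $\theta(\gamma(t))\ge3\pi/2$, and the third property gives equality. So the blow-up limits at $\gamma(t)$ lie in $\mathbb Y(L)$. ∎

*Proof of Theorem 1.3.* Take a film $E$ from Theorem 1.1, and tetrahedral points $p_k$ that tend to a point $x\in\gamma(Z)$. Let $x_k$ be the nearest point of $\gamma$ to $p_k$. By (A), the sets $(E-x_k)/|p_k-x_k|$ subconverge to a sliding minimal set $F$ that contains its boundary line $L$. By upper semicontinuity of the interior density, $F$ has a tetrahedral point at distance $1$ from $L$.

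Since $\theta(x)=3\pi/2$, the density ratios of $F$ at the origin are at most $3\pi/2$. So its blow-in limits are sliding minimal cones that contain $L$ and have density at most $3\pi/2$. If one of them were a half plane or a set of type $\mathbb V$, then (D), applied in large balls, would exclude the tetrahedral point. So they lie in $\mathbb Y(L)$. ∎

*Proof of Proposition 1.2.* The accumulation set is closed, and it lies in $\Gamma$ by Taylor's theorem. Suppose that it contains an open arc. The statements about blow-ups and densities in (A) and (B) hold for these almost minimal sets as well [D1]. The density is upper semicontinuous on the arc, so its restriction to the arc is continuous at some point $x$.

Blow up around tetrahedral points that tend to $x$, as in the previous proof. By near monotonicity and the continuity at $x$, the limit $F$ has density ratio $\theta(x)$ in every ball centered on $L$. So $F$ is a cone with respect to each point of $L$, and hence a union of half planes bounded by $L$. This is impossible, because $F$ has a tetrahedral point. ∎
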